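\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}^{N-1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\title[Traces of Mumford-Shah minimizers in higher dimensions]{The number of traces of Mumford-Shah minimizers in dimension 3 and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
E. De Giorgi conjectured that a Mumford-Shah minimizer in $\R^N$ has finitely many limit values at each point, and in fact at most $N+1$. This is known for $N=2$. We prove that for $N=3$ the number of limit values is bounded by a universal constant, and that the bound $N+1$ is false for every $N\geq 4$. We also prove, in all dimensions, that the complement of the singular set has locally finitely many connected components.
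\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Given an open set $\Omega\subset\R^N$, $N\ge2$, and a function $g\in L^\infty(\Omega)$, a Mumford-Shah minimizer is a pair $(u,K)$ of finite energy that minimizes
\begin{equation}\label{MS}
\int_{\Omega\setminus K}|\nabla u|^2\,dx+\int_{\Omega\setminus K}|u-g|^2\,dx+\HH(K)
\end{equation}
among relatively closed sets $K\subset\Omega$ and functions $u\in H^1(\Omega\setminus K)$. General references are the books \cite{afp,d}.

The function $u$ is bounded, and it is continuous away from $K$. For $x\in\Omega$, let $E(x)$ be the set of all limits of sequences $u(y_k)$ with $y_k\in\Omega\setminus K$ and $y_k\to x$. Equivalently, $E(x)$ is the smallest closed set $C\subset\R$ such that $\dist(u(y),C)\to0$ as $y\to x$. Its elements are the \emph{traces} of $u$ at $x$, and $\alpha(x)$ denotes their number. The following is the second problem on De Giorgi's 1991 list.

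\begin{conjecture}[{\cite[Conjecture 2]{dg91}}]
For every Mumford-Shah minimizer and every $x\in\Omega$, the set $E(x)$ is finite and $\alpha(x)\le N+1$.
\end{conjecture}

C. Labourie and A. Lemenant \cite{LL} proved the conjecture for $N=2$, using the escaping paths of A. Bonnet and G. David \cite{BD,d} and a rigidity theorem of G. David and J.-C. L\'eger \cite{DL}. Finiteness of the traces has since been extended to planar Griffith almost-minimizers \cite{LLL}, and proofs of the planar Mumford-Shah conjecture have been announced \cite{Dea,OAI}. All these works are two-dimensional. For $N\ge3$ it was not known, as far as we are aware, whether $E(x)$ is finite. The first obstacle pointed out in \cite{LL} is the local finiteness of the components of $\Omega\setminus K$, a question of David \cite[page 368]{d}.

Our main result establishes the finiteness part of the conjecture in dimension $3$, and disproves the conjecture in all higher dimensions.

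\begin{theorem}\label{main}\leavevmode
\begin{enumerate}
\item[(i)] There is a universal constant $n_0$ such that every Mumford-Shah minimizer in an open set $\Omega\subset\R^3$ satisfies $\alpha(x)\le n_0$ for all $x\in\Omega$.
\item[(ii)] For every $N\ge4$ there are a function $g\in L^\infty(B(0,1))$ and a Mumford-Shah minimizer in $B(0,1)\subset\R^N$ such that $\alpha(0)=2N$.
\end{enumerate}
\end{theorem}

The proof of (i) goes as follows. We must exclude thin regions of $\Omega\setminus K$, such as long narrow tubes, on which $u$ could take values of its own. Such a region can be cut off at a cost controlled by its volume. We may then replace $u$ there by any constant $t$, and save area by opening holes in $K$ wherever the value on the opposite side is close to $t$ (Proposition \ref{cut}). By the pigeonhole principle, this is efficient if $u$ takes few values on the opposite side (Proposition \ref{volume}). Conversely, if the thin regions have small volume, then $u$ takes few values outside them (Proposition \ref{count}). Combining the two statements improves the exponent $\beta$ in a bound $Cw^\beta$ for the volume of the regions of width less than $w$. In dimension $3$, two rounds lead from $\beta=1$ to some $\beta>2$. This leaves no room for even one tube of width $w$.

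For (ii) we use the cone over the $(N-2)$-skeleton of the cube, which divides $\R^N$ into $2N$ chambers. Its minimality for $N\geq4$ is a theorem of K. Brakke \cite{Br}. We prove a version of it in the ball without boundary conditions (Proposition \ref{partition}), and deduce that a piecewise constant datum with large jumps across this cone is its own minimizer.

Several ingredients come from earlier work. Resetting $u$ on a bounded component in order to open a hole is the way such components are excluded in \cite{BD}, \cite[Section 68]{d} and \cite{LLL}. Moving away from $K$ one scale at a time is also modelled on the construction of escaping paths. Merging small regions with a well-chosen neighbor is the idea behind the elimination lemmas for minimal partitions \cite{MT,TC}. The regularity theory enters only through the porosity theorem of S. Rigot \cite{Ri} and F. Maddalena and S. Solimini \cite{MaSo}. Minimality of high-contrast data with a smooth jump set was proved by calibration in \cite{ABD}. The main new point is the improvement of the exponent in Section \ref{secThin}.

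Along the way we obtain the local finiteness of components in every dimension, with a scale-invariant bound when $N=3$.

\begin{theorem}\label{components}
There are $C=C(N)$ and $r_1=r_1(N,\|g\|_\infty)>0$ with the following property. Let $(u,K)$ be a Mumford-Shah minimizer in $\Omega\subset\R^N$, let $r\le r_1$, and assume that $B(x_0,2r)\subset\Omega$.
\begin{enumerate}
\item[(i)] At most $Cr^{-2N}$ components of $B(x_0,2r)\setminus K$ meet $B(x_0,r)$.
\item[(ii)] If $N=3$, at most $C$ components of $B(x_0,2r)\setminus K$ meet $B(x_0,r)$, and $u(B(x_0,r)\setminus K)$ is covered by at most $C$ intervals of length $r^{1/2}$. In particular, $|u(x)-u(y)|\le Cr^{1/2}$ whenever $x,y$ belong to the same component of $B(x_0,r)\setminus K$.
\end{enumerate}
\end{theorem}

Two questions are left open. Our proof does not give the conjectured value $n_0=4$ in dimension $3$, which seems to require some classification of global minimizers in $\R^3$. We also do not know whether $E(x)$ is always finite when $N\ge4$; Remark \ref{stuck} shows where the argument stops.

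\section{Regular balls and rescaled minimizers}

Unless otherwise indicated, $c$ and $C$ are positive constants depending only on $N$. Balls are open, $B_R=B(0,R)$, and $B_R=\emptyset$ if $R\le0$. We write $|A|$ for the Lebesgue measure of $A$.

As usual, we assume that $K$ is the support in $\Omega$ of the restriction of $\HH$ to $K$. This amounts to removing from $K$ an $\HH$-null set across which $u$ extends as a $C^1$ function, and it affects neither the traces nor the count of components. Recall that $\|u\|_\infty\le\|g\|_\infty$ and that $\Delta u=u-g$ in $\Omega\setminus K$, so that $u\in C^1(\Omega\setminus K)$.

We call a ball $B=B(z,\rho)\subset\Omega$ \emph{regular} if $z\in K$, if $K$ coincides in $B$ with the graph of a $\frac1{10}$-Lipschitz function over some hyperplane, and if $|\nabla u|\le\rho^{-1/2}$ in $B\setminus K$. A ball centered on $K$ and contained in a regular ball is regular. The \emph{sides} of $B$ are its parts strictly above and strictly below the graph. They are star-shaped with respect to the points $z\pm\rho\nu/2$, where $\nu$ is the unit normal of the hyperplane. Hence two points of the same side are joined in that side by a path of length at most $4\rho$.

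We shall use the following known facts.

\begin{proposition}\label{known}
There are $C_0=C_0(N)\ge1$ and $r_0=r_0(N,\|g\|_\infty)\in(0,1]$ such that, for every Mumford-Shah minimizer and every ball $B=B(z,\rho)\subset\Omega$ with $\rho\le r_0$:
\begin{enumerate}
\item[(a)] $\int_{B\setminus K}|\nabla u|^2\,dx+\HH(K\cap B)\le C_0\rho^{N-1}$;
\item[(b)] if $B\cap K=\emptyset$, then $|\nabla u(z)|\le C_0\rho^{-1/2}$;
\item[(c)] if $z\in K$, then $\HH(K\cap B)\ge C_0^{-1}\rho^{N-1}$;
\item[(d)] if $z\in K$, then $B$ contains a regular ball of radius $\rho/C_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a) see \cite[Lemma 7.19]{afp}. Item (b) follows from (a) and the interior gradient estimate for $\Delta u=u-g$. Item (c) is the density bound of \cite{DCL}; see \cite[Theorem 7.21]{afp}.

By \cite{Ri,MaSo} and the $\varepsilon$-regularity theorem \cite[Theorems 8.2 and 8.3]{afp}, if $z\in K$ then $B$ contains a ball of comparable radius, centered on $K$, in which $K$ is a $C^{1,1/4}$ graph with scale-invariant bounds. Estimates for the Neumann problem \cite[Theorem 7.53]{afp}, together with (a), give $|\nabla u|\le C\rho^{-1/2}$ in the concentric ball of half the radius. Shrinking this ball by a dimensional factor gives (d). This formulation is recorded in \cite[Proposition 2.1(iv)]{DPF}; see also the comment on the fidelity term in the introduction of that paper.
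\end{proof}

We decrease $r_0$ so that $4\|g\|_\infty^2r_0\le1$. Let $R\ge1$ and $s>0$ satisfy $Rs\le r_0$ and $B(x,Rs)\subset\Omega$. We call the pair
\[
y\mapsto s^{-1/2}u(x+sy),\qquad s^{-1}(K-x)\cap B_R
\]
a \emph{rescaled minimizer in $B_R$}, with center $x$ and scale $s$. From now until the end of Section \ref{secThin}, $(u,K)$ denotes such a pair. It satisfies (a)--(d) for all balls contained in $B_R$. Moreover,
\begin{equation}\label{minimal}
\int_{B_R\setminus K}|\nabla u|^2+\HH(K)\le\int_{B_R\setminus L}|\nabla v|^2+\HH(L)+|\{v\ne u\}|
\end{equation}
for every admissible pair $(v,L)$ in $B_R$ that agrees with $(u,K)$ outside a compact subset of $B_R$. Indeed, we may truncate $v$ at $\pm s^{-1/2}\|g\|_\infty$. In the original variables, the fidelity term then changes by at most $4\|g\|_\infty^2s^N|\{v\neq u\}|$, while the two other terms carry the factor $s^{N-1}$.

Set $D=B_R\setminus K$ and $d(x)=\dist(x,K)$. For $x,y\in D$ we define
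\[
\sigma(x,y)=\inf_\gamma\int_0^1\big(1+|\nabla u(\gamma(t))|\big)|\gamma'(t)|\,dt\in[0,+\infty],
\]
where $\gamma$ runs over the Lipschitz paths from $x$ to $y$ in $D$. This distance is infinite between different components of $D$, and
\begin{equation}\label{sigma}
|x-y|+|u(x)-u(y)|\le\sigma(x,y).
\end{equation}
Since $\nabla u$ is continuous, a function $\varphi:D\to\R$ that is $1$-Lipschitz for $\sigma$ is locally Lipschitz in $D$, with $|\nabla\varphi|\le1+|\nabla u|$ almost everywhere.

\section{Cutting off a region and opening holes}

The next proposition is the only place where we use \eqref{minimal}.

\begin{proposition}\label{cut}
There is $\varepsilon_0=\varepsilon_0(N)\in(0,1)$ such that the following holds. Let $S\subset D\cap B_{R-2}$ and $t\in\R$. Let $B^i=B(z_i,\rho_i)\subset B_{R-1}$ be finitely many disjoint balls with $z_i\in K$ and $\rho_i\le\varepsilon_0$, such that
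\[
|u-t|\le\varepsilon_0\rho_i^{1/2}\quad\text{in }B^i\setminus(K\cup S).
\]
Then
\[
\sum_i\rho_i^{N-1}\le C|S'|,\qquad\text{where }S'=\{x\in D:\sigma(x,S)<1\}.
\]
\end{proposition}

\begin{proof}
Let $\varphi=\max(0,1-\sigma(\cdot,S))$. For $0<\lambda<1$ set
\[
F_\lambda=\{x\in D:\varphi(x)^2>\lambda\},\qquad\Sigma_\lambda=\{x\in D:\varphi(x)^2=\lambda\}.
\]
Then $S\subset F_\lambda$, both sets lie in $S'\subset B_{R-1}$, and $K\cup\Sigma_\lambda$ is relatively closed in $B_R$. By the coarea formula in $D$,
\begin{equation}\label{coarea}
\int_0^1\HH(\Sigma_\lambda)\,d\lambda\le\int_D2\varphi(1+|\nabla u|)\le\int_D\varphi^2|\nabla u|^2+3|S'|.
\end{equation}
Fix $\lambda$ with $\HH(\Sigma_\lambda)<\infty$. Let $u_\lambda=t$ in $F_\lambda$ and $u_\lambda=u$ elsewhere. This function is $C^1$ away from $K\cup\Sigma_\lambda$, and $|u_\lambda-t|\le\varepsilon_0\rho_i^{1/2}$ in $B^i\setminus K$.

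Take a Lipschitz function $\chi$ with values in $[0,1]$ that vanishes on each $B(z_i,\rho_i/2)$, equals $1$ outside $\bigcup_iB^i$, and satisfies $|\nabla\chi|\le2/\rho_i$ in $B^i$. Our competitor is
\[
v=t+\chi(u_\lambda-t),\qquad L=(K\cup\Sigma_\lambda)\setminus\bigcup_iB(z_i,\rho_i/2).
\]
It is admissible because $v$ is constant on the balls that were removed. In $B^i$ we have $|\nabla v|\le|\nabla u_\lambda|+2\varepsilon_0\rho_i^{-1/2}$, and $\int_{B^i}|\nabla u_\lambda|\le C\rho_i^{N-1/2}$ by (a). Therefore
\[
\int_{B_R\setminus L}|\nabla v|^2\le\int_D|\nabla u|^2-\int_{F_\lambda}|\nabla u|^2+C\varepsilon_0\sum_i\rho_i^{N-1}.
\]
By (c),
\[
\HH(L)\le\HH(K)+\HH(\Sigma_\lambda)-2^{1-N}C_0^{-1}\sum_i\rho_i^{N-1}.
\]
Finally, $|\{v\ne u\}|\le|S'|+C\varepsilon_0\sum_i\rho_i^{N-1}$, since $\rho_i\le\varepsilon_0$. If $\varepsilon_0$ is small enough, \eqref{minimal} yields
\[
c\sum_i\rho_i^{N-1}+\int_{F_\lambda}|\nabla u|^2\le\HH(\Sigma_\lambda)+|S'|.
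\]
We integrate over $\lambda\in(0,1)$ and use \eqref{coarea}. The term $\int_D\varphi^2|\nabla u|^2$ appears on both sides and cancels, leaving $c\sum_i\rho_i^{N-1}\le4|S'|$.
\end{proof}

To apply this, we need places where holes can be opened. Property (d) gives a regular ball near any point $x$, but this ball could be hidden from $x$ by other parts of $K$. We now find one that can be reached from $x$.

\begin{proposition}\label{door}
There are $\kappa\in(0,\varepsilon_0)$ and $d_0\in(0,1/8)$, depending only on $N$, such that the following holds. For every $x\in D\cap B_{R-5}$ with $d(x)\le d_0$ there is a regular ball $G_x\subset B(x,3d(x))$ of radius $\kappa d(x)$, whose sides $G_x^+$ and $G_x^-$ can be labelled so that
\begin{equation}\label{doorEq}
\sigma(x,y)<1\ \text{ for all }y\in G_x^+,\qquad\operatorname*{osc}_{G_x^-}u\le\frac{\varepsilon_0}2\,(\kappa d(x))^{1/2}.
\end{equation}
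\end{proposition}

\begin{proof}
Write $d=d(x)$.

\medskip
\emph{Step 1. Many parallel segments hit $K$.} Applying (d) at a point of $K$ nearest to $x$, we find a regular ball $B(z_1,d/C_0)\subset B(x,2d)$. Let $\nu$ be the corresponding normal, and let $h$ be the signed height above the graph in the direction $\nu$. The function $h$ is $2$-Lipschitz and $h(z_1)=0$. Choose the sign in $x_1=x\pm d\nu/2$ so that $|(z_1-x_1)\cdot\nu|\ge d/2$, and set $e=(z_1-x_1)/|z_1-x_1|$. Then $|e\cdot\nu|\ge1/5$. On every line of direction $e$, the function $h$ is therefore monotone, with slope at least $1/10$ in absolute value.

Let $\Delta=\{y\in e^\perp:|y|<d/(100C_0)\}$. For $y\in\Delta$, the function $h$ vanishes at a point $z_1+y+\tau e$ with $|\tau|\le20|y|$. This point lies in $B(z_1,d/C_0)$, hence in $K$. Let $I_y$ be the segment from $x_1+y$ to this point. It is parallel to $e$, starts in $B(x,3d/4)$, stays in $B(x,2d)$, and ends on $K$.

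\medskip
\emph{Step 2. One of the segments avoids the bad points.} This is the usual way of exploiting porosity. Let $\rho_j=(3C_0)^{-j}d$, let $k\geq1$ be an integer to be chosen, and set
\[
Z=\{z\in K\cap B(x,3d):B(z,\rho_k)\text{ is not regular}\},\qquad U=\{\dist(\cdot,Z)<\rho_k\}.
\]
Let $m$ be the $\HH$-measure of the orthogonal projection of $U$ onto $e^\perp$. For $0\le j<k$, take a maximal family of points of $Z$ at mutual distances at least $2\rho_j$, and let $n_j$ be their number. The balls of radius $3\rho_j$ around them cover $U$, so $m\le Cn_j\rho_j^{N-1}$.

The balls of radius $\rho_j$ around these points are disjoint, and each contains a regular ball $B(z',3\rho_{j+1})$ by (d). Since $\rho_k\le\rho_{j+1}$, the ball $B(z',2\rho_{j+1})$ does not meet $Z$. Thus $K\cap B(z',\rho_{j+1})$ is contained in
\[
K_j=\{z\in K:\rho_{j+1}\le\dist(z,Z)<\rho_j\},
\]
and (c) gives $\HH(K_j)\ge cn_j\rho_j^{N-1}\ge cm$. The sets $K_j$ are disjoint and lie in $B(x,4d)$, so $km\le Cd^{N-1}$ by (a). We fix $k=k(N)$ so large that $m<\HH(\Delta)$. Then some segment $I_y$ does not meet $U$.

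\medskip
\emph{Step 3. Conclusion.} Set $\kappa=(\varepsilon_0/8)^2(3C_0)^{-k}$. Let $p$ be the first point of $I_y$ with $d(p)=\kappa d/2$, and let $z\in K$ be nearest to $p$. Then $z\in B(x,3d)$, and $z\notin Z$ because $p\notin U$. Hence $B(z,\rho_k)$ is regular, and so is $G_x:=B(z,\kappa d)\subset B(x,3d)$. On each side of $G_x$ the oscillation of $u$ is at most
\[
4\kappa d\,\rho_k^{-1/2}=\frac{\varepsilon_0}2(\kappa d)^{1/2}.
\]
Let $G_x^+$ be the side that contains $p$. We reach any of its points by going from $x$ straight to $x_1+y$, then along $I_y$ to $p$, and then inside $G_x^+$. This path has length at most $Cd$. Along it $|\nabla u|\le Cd^{-1/2}$: on the first two pieces by (b), since they stay at distance at least $\kappa d/2$ from $K$, and on the last one by regularity. Its $\sigma$-length is thus at most $Cd^{1/2}$, which is less than $1$ if $d_0$ is small.
\end{proof}

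As a first consequence, a point at distance $d$ from $K$ has access to at least the volume of a tube of width $d$.

\begin{proposition}\label{tube}
There is $c_0=c_0(N)>0$ such that, for all $x\in D\cap B_{R-5}$, the set $V(x)=\{y\in D:\sigma(x,y)<2\}$ satisfies
\[
|V(x)|\ge c_0\min(d(x),1)^{N-1}.
\]
\end{proposition}

\begin{proof}
If $d(x)\le d_0$, apply Proposition \ref{cut} with $S=G_x^+$, the single ball $G_x$, and a value $t$ taken by $u$ in $G_x^-$. By \eqref{doorEq}, the hypothesis holds and $S'\subset V(x)$. If $d(x)>d_0$, then $|\nabla u|\le C$ in $B(x,d_0/2)$ by (b), so $V(x)$ contains a ball of radius $c$.
\end{proof}

\section{Volume of the thin regions}\label{secThin}

For $0<w\le1$ and $a\geq1$ we define
\[
T_w=\{x\in D:d(x)\ge w\},\qquad S(w,a)=\{x\in D\cap B_{R-2a}:\sigma(x,T_w)\ge a\}.
\]
The sets $S(w,a)$ are the thin regions mentioned in the introduction. They increase with $w$ and decrease with $a$, and $d<w$ on $S(w,a)$. By \eqref{sigma},
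\begin{equation}\label{nested}
x\in S(w,a+b)\ \text{ and }\ \sigma(x,y)\le b\quad\Longrightarrow\quad y\in S(w,a).
\end{equation}

Given $\beta\ge1$, we say that $(H_\beta)$ holds in dimension $N$ if there is $a\ge5$ with the following property: for every $R\ge1$ there is $C_R$ such that every rescaled minimizer in $B_R$ satisfies
\begin{equation}\label{Hbeta}
|S(w,a)|\le C_Rw^\beta\qquad\text{for all }0<w\le1.
\end{equation}
It is important that $a$ does not depend on $R$. In this section, $C_R$ may depend on $R$, $N$ and the exponents, but not on the minimizer or on $g$.

Property $(H_1)$ holds with $a=5$. Indeed, by (a) and (c), a maximal family of points of $K\cap B_{R-9}$ at mutual distances at least $2w$ has at most $C_Rw^{1-N}$ elements, and the balls of radius $3w$ around them cover $S(w,5)$.

We first bound the volume of a thin region in terms of the number of values taken outside a larger one.

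\begin{proposition}\label{volume}
Let $0<\eta\le w\le1$ with $\eta\le d_0$, and let $5\le a\le b$. Assume that the values of $u$ on $(D\cap B_{R-2b})\setminus S(w,a+1)$ are covered by $n$ intervals of length $1$. Then
\[
|S(\eta,b+2)|\le C\eta\,|S(w,a)|+Cn\,\eta^{1/2}\,|S(\eta,b)|.
\]
\end{proposition}

\begin{proof}
Fix $\rho=2^{-j}\eta$ with $j\ge0$, and let
\[
X_\rho=\{x\in S(\eta,b+2):\rho/2\le d(x)<\rho\}.
\]
Take a maximal family $(x_i)_{i\in I}$ of points of $X_\rho$ at mutual distances at least $6\rho$. Then $|X_\rho|\le C\rho^N\#I$. The balls $G_i=G_{x_i}$ of Proposition \ref{door} are disjoint, lie in $B_{R-2b}$, and have radii between $\kappa\rho/2$ and $\kappa\rho$. By \eqref{doorEq} and \eqref{nested},
\[
G_i^+\subset S(\eta,b+1)\subset S(w,a+1).
\]

Let $I_1$ be the set of indices for which $G_i^-$ is also contained in $S(w,a+1)$. We apply Proposition \ref{cut} to these balls, with $S=S(w,a+1)$ and $t=0$. The condition on $u$ is empty, and $S'\subset S(w,a)$ by \eqref{nested}. Hence
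\[
\rho^{N-1}\#I_1\le C|S(w,a)|.
\]

For $i\in I\setminus I_1$, pick $y_i\in G_i^-\setminus S(w,a+1)$. By assumption, the numbers $u(y_i)$ are covered by at most $Cn\rho^{-1/2}$ intervals of length $\frac{\varepsilon_0}2(\kappa\rho/2)^{1/2}$. Let $J$ be one of them and let $t\in J$. If $u(y_i)\in J$, then \eqref{doorEq} gives $|u-t|\le\varepsilon_0(\kappa d(x_i))^{1/2}$ in $G_i^-$. Proposition \ref{cut}, now with $S=S(\eta,b+1)$, shows that there are at most $C\rho^{1-N}|S(\eta,b)|$ such indices. Summing over $J$,
\[
\rho^{N-1}\#(I\setminus I_1)\le Cn\rho^{-1/2}|S(\eta,b)|.
\]

Altogether $|X_\rho|\le C\rho|S(w,a)|+Cn\rho^{1/2}|S(\eta,b)|$, and it remains to sum over $j$.
\end{proof}

In the opposite direction, a volume bound limits the number of values.

\begin{proposition}\label{count}
Assume $(H_\beta)$ for some $1\le\beta\le N-1$, with constant $a$, and let $\gamma>N-1-\beta$. There is $a_1\ge a+1$, independent of $R$, such that for every rescaled minimizer in $B_R$ and every $0<w\le1$, the set $u(T_w\cap B_{R-a_1})$ is covered by at most $C_Rw^{-\gamma}$ intervals of length $1$.
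\end{proposition}

\begin{proof}
Fix an integer $m\ge1$ such that $N-1-\beta+\beta/m\le\gamma$. Set $w_k=w^{k/m}$ for $0\le k\le m$, and
\[
Y_0=T_1\cap B_{R-5},\qquad Y_k=T_{w_k}\cap S(w_{k-1},a+2)\quad(1\le k\le m).
\]
Consider points of $Y_k$ at which the values of $u$ are mutually at least $4$ apart. By \eqref{sigma} the corresponding sets $V(x)$ are disjoint, and by Proposition \ref{tube} each has measure at least $c_0w_k^{N-1}$. If $k=0$, there are at most $C_R$ such points. If $k\ge1$, the sets $V(x)$ lie in $S(w_{k-1},a)$, so the number of points is at most
\[
C_R\,w_{k-1}^\beta\,w_k^{1-N}=C_R\,w^{-\beta/m}\,w_k^{-(N-1-\beta)}\le C_Rw^{-\gamma}.
\]
Thus, with $Y=Y_0\cup\dots\cup Y_m$, the set $u(Y)$ is covered by $C_Rw^{-\gamma}$ unit intervals.

Let $a_1=(m+2)(a+2)$ and $x\in T_w\cap B_{R-a_1}$. We claim that $\sigma(x,Y)\le m(a+2)$, which by \eqref{sigma} will finish the proof. Start from $x_m=x$, and suppose that we have found $x_k\in T_{w_k}$ with $\sigma(x,x_k)\le(m-k)(a+2)$. Then $x_k\in B_{R-2(a+2)}$. If $x_k\in Y_k$, which is automatic for $k=0$, the claim is proved. Otherwise $\sigma(x_k,T_{w_{k-1}})<a+2$, and this provides the next point $x_{k-1}$.
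\end{proof}

Together, the two propositions improve the exponent.

\begin{proposition}\label{improve}
Assume $(H_\beta)$ for some $1\le\beta\le N-1$. If $q\ge1$ and $q>2(N-1-\beta)$, then $(H_{1+\beta/q})$ holds.
\end{proposition}

\begin{proof}
Choose $\gamma$ with $N-1-\beta<\gamma<q/2$, and let $a,a_1$ be as in Proposition \ref{count}. Given $0<\eta\le d_0$, set $w=\eta^{1/q}\in[\eta,1]$.

Let $b\ge a_1$ and $y\in(D\cap B_{R-2b})\setminus S(w,a+1)$. Since $y\in B_{R-2(a+1)}$, there is $y'\in T_w$ with $\sigma(y,y')<a+1$. By \eqref{sigma}, we have $y'\in B_{R-a_1}$ and $|u(y)-u(y')|<a+1$. Proposition \ref{count} then shows that the assumption of Proposition \ref{volume} holds with $n\le C_Rw^{-\gamma}$. Using \eqref{Hbeta}, we obtain
\[
|S(\eta,b+2)|\le C_R\,\eta^{1+\beta/q}+C_R\,\eta^\mu\,|S(\eta,b)|\qquad\text{for all }b\ge a_1,
\]
where $\mu=\frac12-\frac\gamma q>0$. Fix an integer $k$ with $k\mu\ge1+\beta/q$. Starting from $|S(\eta,a_1)|\le|B_R|$ and iterating $k$ times, we get
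\[
|S(\eta,a_1+2k)|\le C_R\,\eta^{1+\beta/q}.
\]
For $d_0<\eta\le1$ this bound is trivial. The number $a_1+2k$ does not depend on $R$, as required.
\end{proof}

\begin{proposition}\label{three}
If $N=3$, then $(H_{41/20})$ holds.
\end{proposition}

\begin{proof}
We start from $(H_1)$. Proposition \ref{improve} with $q=5/2>2$ gives $(H_{7/5})$. We apply it again with $\beta=7/5$ and $q=4/3>6/5$, and obtain the exponent $1+21/20$.
\end{proof}

\begin{remark}\label{stuck}
What we need below is an exponent larger than $N-1$. If $N\ge4$ and $\beta<3/2$, Proposition \ref{improve} requires $q>3$, so the new exponent is again smaller than $3/2$.
\end{remark}

\section{Finite number of components and H\"older estimates}

We return to a Mumford-Shah minimizer $(u,K)$ in $\Omega$, and keep the notation $d(x)=\dist(x,K)$. We treat two cases at once:
\[
\theta=1\ \text{ and }\ N=3,\qquad\text{or}\qquad\theta=1/3\ \text{ and }\ N\ge2.
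\]

\begin{proposition}\label{double}
There are $\Lambda=\Lambda(N)\ge1$ and $r_1=r_1(N,\|g\|_\infty)\in(0,r_0]$ such that the following holds. Let $x\in\Omega\setminus K$ satisfy $\Lambda d(x)^\theta\le r_1$ and $B(x,\Lambda d(x)^\theta)\subset\Omega$. Then a path in $\Omega\setminus K$ of length at most $\Lambda d(x)^\theta$ joins $x$ to a point $x'$ such that
\[
d(x')=2d(x)\qquad\text{and}\qquad|u(x')-u(x)|\le\Lambda d(x)^{\theta/2}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1. Reduction to a volume bound.} Let $a\ge5$ and $R=2a+5$. Consider a rescaled minimizer in $B_R$ with center $x$ and scale $s$, and suppose that $w:=2d(x)/s$ satisfies $w\le1$ and
\begin{equation}\label{noroom}
|S(w,a)|<c_0(w/2)^{N-1}.
\end{equation}
The origin is at distance $w/2$ from the rescaled singular set. By Proposition \ref{tube}, $V(0)$ is not contained in $S(w,a)$, so $0\notin S(w,a+2)$ by \eqref{nested}. As $0\in B_{R-2(a+2)}=B_1$, this means that $\sigma(0,T_w)<a+2$.

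Take a path from $0$ to $T_w$ of $\sigma$-length less than $a+2$, and stop it when it first reaches $T_w$. It stays in $B_{a+2}$, so the part of the singular set outside $B_R$ plays no role. In the original variables, we get a path of length at most $Rs$ from $x$ to a point $x'$ with $d(x')=sw=2d(x)$ and $|u(x')-u(x)|\le Rs^{1/2}$.

\medskip
\emph{Step 2. The case $\theta=1$, $N=3$.} Let $a$ be given by Proposition \ref{three}. Since $41/20>2$, there is a universal $w\in(0,1]$ for which \eqref{noroom} holds for all rescaled minimizers in $B_R$. We take $s=2d(x)/w$, $\Lambda=2R/w$ and $r_1=r_0$. The rescaling is allowed because $Rs=\Lambda d(x)$.

\medskip
\emph{Step 3. The case $\theta=1/3$.} Here we count values using only the boundedness of $u$. Take $a=5+8N$, $\Lambda=2R$ and $s=(2d(x))^{1/3}$. Then $w=s^2$ and $Rs\le\Lambda d(x)^{1/3}\le r_1$. The whole range of the rescaled function is covered by $n\le1+2\|g\|_\infty s^{-1/2}$ unit intervals. If $r_1\le d_0$, Proposition \ref{volume}, applied with both widths equal to $w$ and both distance parameters equal to $b$, gives
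\[
|S(w,b+2)|\le C(1+\|g\|_\infty)\,s^{1/2}\,|S(w,b)|\qquad\text{for all }b\ge5.
\]
After $4N$ iterations, $|S(w,a)|\le C(1+\|g\|_\infty)^{4N}w^N$. This implies \eqref{noroom} if $r_1$ is small enough.
\end{proof}

\begin{proposition}\label{access}
There are $c_1,C_1>0$, depending only on $N$, such that the following holds. If $x\in\Omega\setminus K$, $r\le r_1$ and $B(x,r)\subset\Omega$, then the component of $x$ in $B(x,r)\setminus K$ contains a ball of radius $c_1r^{1/\theta}$ on which $|u-u(x)|\le C_1r^{1/2}$.
\end{proposition}

\begin{proof}
Set $\rho=(r/(10\Lambda))^{1/\theta}\le r/10$ and $d_j=2^jd(x)$. Let $J\ge0$ be the first integer with $2^Jd(x)\ge\rho$. Then
\[
\sum_{j<J}\Lambda d_j^\theta\le\frac{\Lambda\rho^\theta}{1-2^{-\theta}}\le\frac r2.
\]
We can therefore apply Proposition \ref{double} $J$ times in a row, starting from $x$: all the balls and paths involved stay within distance $r/2$ of $x$. We reach a point $y$ with $d(y)\ge\rho$ and
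\[
|u(y)-u(x)|\le\sum_{j<J}\Lambda d_j^{\theta/2}\le Cr^{1/2}.
\]
The ball $B(y,\rho)$ lies in $B(x,r)\setminus K$. By (b), we have $|u-u(y)|\le C\rho^{1/2}$ in $B(y,\rho/2)$, which is the required ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{components}]
Let $x_1,\dots,x_n\in B(x_0,r)\setminus K$. Assume that for all $i\ne j$, either $x_i$ and $x_j$ lie in different components of $B(x_0,2r)\setminus K$, or $|u(x_i)-u(x_j)|>2C_1r^{1/2}$. Then the balls that Proposition \ref{access} associates with these points are disjoint and contained in $B(x_0,2r)$. Hence
\[
n\le(2/c_1)^Nr^{N-N/\theta}.
\]
With $\theta=1/3$, this proves (i).

For $N=3$ and $\theta=1$ we get $n\le(2/c_1)^3$, which bounds the number of components in (ii). It also bounds the size of a maximal family of values in $u(B(x_0,r)\setminus K)$ that are mutually more than $2C_1r^{1/2}$ apart. So this set is covered by a universal number of intervals of length $4C_1r^{1/2}$, and we subdivide them. Finally, the image under $u$ of a component of $B(x_0,r)\setminus K$ is an interval, whose length cannot exceed the total length of the covering.
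\end{proof}

\section{A calibration for the cone over the cube}

In this section $N\ge4$ and $\Omega=B(0,1)$. Let $\mathcal A=\{\pm e_1,\dots,\pm e_N\}$ and
\[
\Omega_a=\{x\in\Omega:a\cdot x>b\cdot x\text{ for all }b\in\mathcal A\setminus\{a\}\},\qquad K_0=\Omega\setminus\bigcup_{a\in\mathcal A}\Omega_a.
\]
The minimality of this partition under fixed boundary values, and its proof by means of one vector field for each chamber, are due to Brakke \cite{Br}; see also the paired calibrations of G. Lawlor and F. Morgan \cite{LM}. We need to modify the fields, so we give explicit ones and check them. Consider the polynomials
\[
P(s)=\frac{11+9s-3s^2-s^3}{16},\qquad Q(s)=\frac{P'(s)}3=\frac{(1-s)(3+s)}{16}.
\]
On $[-1,1]$, $P$ increases from $0$ to $1$ and $Q$ decreases from $1/4$ to $0$. For $x\ne0$ write $y=x/|x|_\infty$, where $|x|_\infty=\max_i|x_i|$, and define
\[
\xi_a(x)=\frac1{\sqrt2}\big(P(a\cdot y)\,a-\tau\,Q(a\cdot y)\,y\big),\qquad\tau=\frac3{N-1}\le1.
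\]
These fields are bounded, homogeneous of degree $0$, and locally Lipschitz in $\R^N\setminus\{0\}$.

\begin{proposition}\label{fields}
For all $a,b\in\mathcal A$:
\begin{enumerate}
\item[(i)] if $a\perp b$, then $\xi_a-\xi_b=(a-b)/\sqrt2$ on $(\partial\Omega_a\cap\partial\Omega_b)\setminus\{0\}$;
\item[(ii)] $\dive\xi_a\le0$ almost everywhere in $\Omega$, with equality in $\Omega_a$;
\item[(iii)] $|\xi_a-\xi_b|\le1$.
\end{enumerate}
\end{proposition}

\begin{proof}
On the interface we have $a\cdot y=b\cdot y=1$, which gives (i).

In $\Omega_b$ we have $y=x/(b\cdot x)$. Setting $s=a\cdot y$, we find
\[
\dive y=\frac{N-1}{b\cdot x},\qquad y\cdot\nabla s=0,\qquad a\cdot\nabla s=\frac{1-s\,(a\cdot b)}{b\cdot x}.
\]
Since $\tau(N-1)Q=P'$, it follows that $\sqrt2\dive\xi_a=-sP'(s)(a\cdot b)/(b\cdot x)$. This vanishes if $b\perp a$. It also vanishes if $b=a$, because then $s=1$. If $b=-a$, then $s=-1$ and it is negative. This proves (ii).

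For (iii), assume first that $a\perp b$. By symmetry we may suppose that $s=a\cdot y\le t=b\cdot y$. Then $\delta=\tau(Q(s)-Q(t))$ lies in $[0,\tau Q(s)]$, and
\[
2|\xi_a-\xi_b|^2=P(s)^2+P(t)^2+2\delta\big(tP(t)-sP(s)\big)+\delta^2|y|^2.
\]
We have $P(t)^2\le1$ and $tP(t)-sP(s)\le1-sP(s)$, and the last quantity is nonnegative. Also $\tau^2|y|^2\le\tau^2(s^2+N-1)\le s^2+3$. Therefore, with $P=P(s)$ and $Q=Q(s)$,
\[
2|\xi_a-\xi_b|^2\le P^2+1+2Q(1-sP)+Q^2(s^2+3)=(P-sQ)^2+1+2Q+3Q^2.
\]
In terms of $p=1-s\in[0,2]$, we have $Q=p(4-p)/16$ and $P-sQ=1-p(4+p)/16$. The right-hand side then equals $2-p^3(4-p)/64\le2$.

It remains to consider $b=-a$. Since $P(s)+P(-s)=(11-3s^2)/8$ and $Q(s)-Q(-s)=-s/4$,
\[
\sqrt2\,(\xi_a-\xi_{-a})=\frac{11-3s^2}8\,a+\frac{\tau s}4\,y.
\]
The component along $a$ lies between $0$ and $(11-s^2)/8$. The orthogonal part has squared norm at most $\tau^2s^2(N-1)/16\le3s^2/16$. Hence
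\[
2|\xi_a-\xi_{-a}|^2\le\frac{121-10s^2+s^4}{64}<2.\qedhere
\]
\end{proof}

Problem \eqref{MS} has no boundary condition, so we must compare $(\Omega_a)$ with partitions that have arbitrary boundary values.

\begin{proposition}\label{partition}
Let $(F_a)_{a\in\mathcal A}$ be a partition of $\Omega$, up to a null set, into sets of finite perimeter. Set $\Sigma=\Omega\cap\bigcup_a\partial^*F_a$ and $W=\bigcup_a(F_a\setminus\Omega_a)$. Then
\[
\HH(K_0)\le\HH(\Sigma)+(N+1)|W|.
\]
\end{proposition}

\begin{proof}
Let $\zeta_a=\xi_a-(\xi_a\cdot x)x$. This field is tangent to $\partial\Omega$. Since $I-x\otimes x$ has norm at most $1$ in $\Omega$, we still have $|\zeta_a-\zeta_b|\le1$. On the interface between $\Omega_a$ and $\Omega_b$ we have $(a-b)\cdot x=0$, so $\zeta_a-\zeta_b=(a-b)/\sqrt2$ there. By homogeneity, $\dive\zeta_a=\dive\xi_a-(N+1)\,\xi_a\cdot x$. Proposition \ref{fields} thus gives
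\begin{equation}\label{divs}
\dive\zeta_b-\dive\zeta_a\le N+1\qquad\text{in }\Omega_a.
\end{equation}

Almost every point of $\Sigma$, with respect to $\HH$, belongs to exactly two of the reduced boundaries, and the outer normals $\nu_a$ there are opposite \cite[Theorem 4.17]{afp}. By the Gauss-Green formula,
\[
\sum_a\int_{F_a}\dive\zeta_a=\frac12\sum_{a\ne b}\int_{\Omega\cap\partial^*F_a\cap\partial^*F_b}(\zeta_a-\zeta_b)\cdot\nu_a\,d\HH\ge-\HH(\Sigma).
\]
The sphere $\partial\Omega$ does not contribute. Neither does the origin, as one sees by removing a small ball, because $\zeta_a$ is bounded and $|\nabla\zeta_a|\le C/|x|$.

For the partition $(\Omega_a)$, opposite chambers touch only at the origin, and $\nu_a=(b-a)/\sqrt2$ on the other interfaces. The same computation gives $\sum_a\int_{\Omega_a}\dive\zeta_a=-\HH(K_0)$. Subtracting and using \eqref{divs},
\[
\HH(K_0)-\HH(\Sigma)\le\sum_{a\ne b}\int_{\Omega_a\cap F_b}(\dive\zeta_b-\dive\zeta_a)\le(N+1)|W|.\qedhere
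\]
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main} (i)]
Let $x\in\Omega\subset\R^3$. For all small $r$, the set $E(x)$ is contained in the closure of $u(B(x,r)\setminus K)$. By Theorem \ref{components} (ii), it is covered by $n_0$ closed intervals of length $r^{1/2}$, where $n_0$ is universal. Since $r$ is arbitrarily small, $E(x)$ has at most $n_0$ elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (ii)]
Let $\Omega=B(0,1)$, and relabel the chambers of the previous section as $\Omega_1,\dots,\Omega_{2N}$. Fix $M>0$ with $M^2\ge18(N+1)$, and set $g=kM$ in $\Omega_k$. The pair $(g,K_0)$ has energy $\HH(K_0)$, and its traces at the origin are $M,2M,\dots,2NM$. We only have to show that it is a minimizer.

Let $(v,L)$ be a competitor of finite energy. By truncation we may assume that $M\le v\le2NM$. Then $v\in BV(\Omega)$ by \cite[Proposition 4.4]{afp}. For $1\le k<2N$, let $I_k=\big((k+\frac13)M,(k+\frac23)M\big)$. By the coarea formula, there is $t_k\in I_k$ such that $\{v>t_k\}$ has finite perimeter in $\Omega$ and
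\[
\HH\big(\partial^*\{v>t_k\}\cap(\Omega\setminus L)\big)\le\frac3M\int_{\{v\in I_k\}}|\nabla v|.
\]
Where $v\in I_k$ we have $|v-g|\ge M/3$, and therefore
\[
|\nabla v|^2+\frac12|v-g|^2\ge\frac{\sqrt2M}3|\nabla v|\ge\frac3M|\nabla v|.
\]
Set $F_k=\{t_{k-1}<v\le t_k\}$, with $t_0=-\infty$ and $t_{2N}=+\infty$, and define $\Sigma$ and $W$ as in Proposition \ref{partition}. Up to an $\HH$-null set, $\Sigma$ is contained in the union of the sets $\partial^*\{v>t_k\}$. Since the intervals $I_k$ are disjoint,
\[
\HH(\Sigma)\le\HH(L)+\int_{\Omega\setminus L}|\nabla v|^2+\frac12\int_{\Omega\setminus L}|v-g|^2.
\]
On $F_k$ we have $|v-kM|\le2M/3$. Hence $|v-g|\ge M/3$ almost everywhere in $W$, and
\[
(N+1)|W|\le\frac{M^2}{18}|W|\le\frac12\int_{\Omega\setminus L}|v-g|^2.
\]
Adding the last two inequalities and applying Proposition \ref{partition}, we find that the energy of $(v,L)$ is at least $\HH(K_0)$. Thus $(g,K_0)$ is a minimizer, and $\alpha(0)=2N>N+1$.
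\end{proof}

\end{document}
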